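\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[a4paper,margin=2.7cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\A}{\mathbb A}
\newcommand{\G}{\mathbb G}
\renewcommand{\P}{\mathbb P}
\newcommand{\sA}{\mathcal A}
\newcommand{\sE}{\mathcal E}
\newcommand{\sF}{\mathcal F}
\newcommand{\sK}{\mathcal K}
\newcommand{\sO}{\mathcal O}
\newcommand{\sZ}{\mathcal Z}
\newcommand{\fm}{\mathfrak m}
\newcommand{\eps}{\varepsilon}
\newcommand{\ov}{\overline}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\nr}{\mathrm{nr}}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
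\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Cor}{Cor}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\divf}{div}
\DeclareMathOperator{\ord}{ord}

\begin{document}
\title[Zero-cycles on rational surfaces]{Brauer--Manin pairing and zero-cycles on rational surfaces over number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{quote}\emph{Abstract.}
We prove the Colliot-Th\'el\`ene--Sansuc conjecture on zero-cycles of degree zero for every geometrically rational surface over a number field which has zero-cycles of degree one everywhere locally and whose Picard lattice is split by a Galois extension of squarefree degree. The result is unconditional, and it applies to minimal del Pezzo surfaces of degrees one and two. We also obtain a Hasse principle for the third unramified cohomology. The main tool is a local--global principle for the Suslin homology of arbitrary smooth varieties, which we apply to a Quot scheme of twisted sheaves.
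\end{quote}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Objective of the paper}
The Brauer--Manin pairing on a surface over a local field is closely tied to the third unramified cohomology of the surface. Krishna--Rathore \cite{KR} recently combined this link with Suslin homology to study the kernels of the pairing on open surfaces. Behind the local theory stands a global question: which families of local zero-cycles come from a global one? The expected answer is that the Brauer--Manin pairing gives the only constraint.

Our aim is to prove this for a class of rational surfaces that carry no conic bundle structure in general. Unramified cohomology and the Suslin homology of open varieties are again the tools, now over a number field.

\subsection{The local--global sequence}
Let $k$ be a number field. By a \emph{rational surface} we mean a smooth projective surface $X$ over $k$ such that $\ov X = X_{\ov k}$ is rational. Let $A_0(X)\subset \CH_0(X)$ be the subgroup of classes of degree zero, and write $X_v = X_{k_v}$. By Bloch \cite{Bloch} and Colliot-Th\'el\`ene \cite{CT83}, the groups $A_0(X)$ and $\bigoplus_v A_0(X_v)$ are finite. The local Brauer--Manin pairings yield a complex
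\begin{equation}\label{eq:E0}
A_0(X)\longrightarrow \bigoplus_v A_0(X_v)\longrightarrow \Hom(\Br(X)/\Br(k),\Q/\Z).
\end{equation}
In 1981, Colliot-Th\'el\`ene and Sansuc \cite{CTS} conjectured that it is exact. This was the origin of conjecture (E) on zero-cycles, for whose statement we refer to \cite[\S 1.1]{Witt}.

Salberger \cite{Sal} proved the conjecture for conic bundles over $\P^1_k$. The fibration theorems which grew out of his proof, culminating in that of Harpaz--Wittenberg \cite{HW}, require rationally connected fibers. Arguments with Selmer groups go beyond such fibrations, but they rely on the finiteness of Tate--Shafarevich groups; see \cite{CSS} for a recent instance. Over global function fields, the corresponding problem was treated by Tian \cite{Tian} and Tian--Xu \cite{TX}, using geometry over finite fields. Over number fields, we know of no general result for del Pezzo surfaces of degree one or two and Picard rank one.

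Let $G_X$ be the image of the absolute Galois group of $k$ in the automorphism group of $\Pic(\ov X)$. Our main result is the following.

\begin{thm}\label{thm:main}
Let $X$ be a rational surface over a number field $k$ such that every $X_v$ has a zero-cycle of degree one. Let $\ell$ be a prime such that $\ell^2\nmid |G_X|$. Then the sequence
\[
0\to A_0(X)\{\ell\}\to \bigoplus_v A_0(X_v)\{\ell\}\to \Hom(\Br(X)/\Br(k),\Q/\Z)
\]
is exact. In particular, \eqref{eq:E0} is exact if $|G_X|$ is squarefree.
\end{thm}

For example, blow up eight rational points of $\P^2_k$ in general position, and twist the resulting surface by its Bertini involution along any quadratic extension. This gives a del Pezzo surface of degree one and Picard rank one with $|G_X|=2$ and $\Br(X)/\Br(k)\cong(\Z/2)^8$. Seven points and the Geiser involution give surfaces of degree two with $\Br(X)/\Br(k)\cong(\Z/2)^6$.

\begin{remk}
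We do not prove the whole conjecture. Our argument uses cyclic algebras of prime degree, and it does not reach the primes $\ell$ with $\ell^2\mid |G_X|$. Nor does it produce zero-cycles of degree one.
\end{remk}

\subsection{Conjecture (E) and del Pezzo surfaces of degree one}
A del Pezzo surface of degree one always has a rational point, so Theorem~\ref{thm:main} has the following consequences.

\begin{cor}\label{cor:E}
Conjecture {\rm (E)} holds for:
\begin{enumerate}
\item every rational surface $X$ with a zero-cycle of degree one and $|G_X|$ squarefree;
\item every smooth projective variety fibered over $\P^n_k$ whose generic fiber is a del Pezzo surface of degree one, with Picard lattice split by a Galois extension of squarefree degree.
\end{enumerate}
\end{cor}

For a general del Pezzo surface of degree one, $G_X$ is the full Weyl group $W(E_8)$. In this case only a local condition is needed.

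\begin{thm}\label{thm:generic}
Let $X$ be a del Pezzo surface of degree one over $k$ with $G_X=W(E_8)$. Let $v$ be a place whose decomposition group in $G_X$ has squarefree order, for instance a real place. Then the image of $A_0(X)$ in $\bigoplus_w A_0(X_w)$ contains $A_0(X_v)$. If this condition holds at every place with $A_0(X_v)\ne0$, then $X$ satisfies conjecture {\rm (E)}.
\end{thm}

\subsection{Hasse principle for unramified cohomology}
The cohomological counterpart of Theorem~\ref{thm:main} reads as follows.

\begin{thm}\label{thm:H3}
Let $X$ be a rational surface over $k$ with a zero-cycle of degree one. If $\ell^2\nmid|G_X|$, then the map
\[
H^3_{\nr}(X,\Q_\ell/\Z_\ell(2))\to\prod_v H^3_{\nr}(X_v,\Q_\ell/\Z_\ell(2))
\]
is injective.
\end{thm}

\subsection{A local--global principle for Suslin homology}
The arithmetic input for these results is a theorem valid in every dimension. We write $H^S_0(W)$ for the Suslin homology of $W$. It equals $\CH_0(W)$ when $W$ is projective.

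\begin{thm}\label{thm:suslin}
Let $W$ be a smooth quasi-projective variety over a number field $k$. Let $K/k$ be a cyclic extension of prime degree, let $a\in\sO(W)^\times$, and let $Z\to W$ be the Severi--Brauer scheme of the cyclic algebra $(K/k,a)$. A class in $H^S_0(W)$ which lies in the image of $H^S_0(Z_v)$ for every place $v$ lies in the image of $H^S_0(Z)$.
\end{thm}

For projective curves, statements of this kind go back to Kato's Hasse principle \cite{Kato} and to the work of Colliot-Th\'el\`ene \cite{CT00} and Frossard \cite{Fro} on Severi--Brauer fibrations. Here the base is arbitrary, and nothing is assumed about its arithmetic.

\subsection{Overview of proofs}
A transfer argument reduces Theorem~\ref{thm:main} to the case where $X$ is split by a cyclic extension $K/k$ of degree $\ell$. By Bloch's method, the obstruction to realizing a given family of local cycles is then a sum of symbols in $K_2(k(X))$, taken modulo norms from $K$ and constants.

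We interpret each symbol as an invariant of a sheaf of modules over a cyclic algebra $(K/k,a)$ on $X$. These sheaves, with $a$ allowed to vary, are parametrized by a smooth variety $W$. By Weil reciprocity, the invariant factors through $H^S_0(W)$ modulo the image of $H^S_0(Z)$. The obstruction thus becomes a zero-cycle on $W$. We use the Merkurjev--Suslin theorem to construct families of sheaves which kill this zero-cycle over each completion. Theorem~\ref{thm:suslin} then kills it over $k$.

We prove Theorem~\ref{thm:suslin} in \S\ref{sec:suslin}. The invariant is defined in \S\ref{sec:symbol}, the local families are constructed in \S\ref{sec:local}, and the variety $W$ in \S\ref{sec:quot}. The remaining proofs are in \S\ref{sec:proofs}.

\subsection{Notation}
Varieties are quasi-projective and need not be connected. A \emph{local field} is a finite extension of a completion of $k$, possibly archimedean. For a smooth curve $C$, we let $\ov C$ be its smooth compactification and put $\partial C=\ov C\setminus C$.

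We fix a prime $\ell$, a cyclic extension $K/k$ of degree $\ell$, and a generator $\sigma$ of $G=\mathrm{Gal}(K/k)$. Let $\psi\in H^1(k,\Z/\ell)$ be the character with $\psi(\sigma)=1$, and let $N$ denote the norm for $K/k$. For a field $F\supset k$, put $K_F=K\otimes_kF$. For a $k$-scheme $W$ and $a\in\sO(W)^\times$, put $W_K=W\otimes_kK$ and
\[
\sA_a=\bigoplus_{j=0}^{\ell-1}(K\otimes_k\sO_W)\tau^j,\qquad \tau x=\sigma(x)\tau,\quad \tau^\ell=a .
\]

\section{Suslin homology modulo split points}\label{sec:suslin}
In this section we prove Theorem~\ref{thm:suslin}. We first treat curves. We then show that finitely many local relations can be carried by one curve defined over $k$.

\subsection{The group $Q(W)$}
Let $W$ be a smooth variety over a field $F\supset k$. The group $H^S_0(W)$ is the quotient of $Z_0(W)$ by the cycles $g_*\divf(h)$, where $g\colon C\to W$ is a morphism from a smooth curve and $h$ is an invertible rational function on $C$ equal to $1$ on $\partial C$ \cite[Thm.~5.1]{Schmidt}. For such an $h$, the function $t=h/(h-1)$ is finite on $t^{-1}(\A^1)\subset C$, and $\divf(h)$ is the difference of its fibers over $0$ and $1$. For a smooth affine curve $B$, we have $H^S_0(B)=\Pic(\ov B,\partial B)$.

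Fix $a\in\sO(W)^\times$. We call a closed point $w$ \emph{split} if $\sA_a$ splits over $F(w)$, that is, if $a(w)$ is a norm from $K_{F(w)}$. We define
\[
Q(W)=H^S_0(W)/\bigl(\ell H^S_0(W)+\langle\text{split points}\rangle\bigr).
\]
As $\ell$ is prime, $Q(W)$ is the cokernel of the push-forward from the Severi--Brauer scheme of $\sA_a$. It is covariant for morphisms compatible with $a$, and it has restriction and norm maps for finite extensions of $F$. Theorem~\ref{thm:suslin} says that $Q(W)\to\prod_vQ(W_v)$ is injective when $F=k$.

\begin{lem}\label{lem:move}
Let $B$ be a smooth affine curve over $F$, and assume that $K_F$ is a field. A divisor on $B_K$ of sufficiently large degree on each geometric component is equivalent in $H^S_0(B_K)$ to an effective divisor $E$ such that $N(E)$ is supported on split points. In particular, every element of $\ell H^S_0(B)$ is represented by a cycle supported on split points.
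\end{lem}
\begin{proof}
The sections of the associated line bundle on $\ov B_K$ which equal $1$ on the boundary form an affine space over $K_F$, without base points. Over $\ov F$, the conjugates of a section are independent coordinates on the Weil restriction of this space. So the divisor $E$ of a general section is disjoint from $\sigma E$. Every point of $N(E)$ then has a residue field containing $K$, and is split. For the last assertion, write $\ell z=N(z_K+D)-N(D)$ with $D$ of large degree.
\end{proof}

\begin{lem}\label{lem:etale}
There are a smooth affine variety $W'$, an \'etale map $\pi\colon W'\to\A^M$, a morphism $W'\to W$ and a closed subvariety $W_1\subset W'$ with the following properties. Every closed point of $W$ lifts to $W_1$ with the same residue field, and $Q(W_1)\to Q(W)$ is bijective over every extension of $F$.
\end{lem}
\begin{proof}
By Jouanolou's device, there is an affine torsor $W_1\to W$ under a vector bundle. Points and affine curves in $W$ lift to $W_1$, and two lifts of a point lie on an affine line in a fiber. This gives the assertions about $W_1$. Embed $W_1$ in $\A^M$, and realize its normal bundle as a subbundle of $W_1\times\A^M$. The addition map from this bundle to $\A^M$ is \'etale along the zero section. Let $W'$ be its \'etale locus. It is the complement of a Cartier divisor in an affine variety, hence affine.
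\end{proof}

\subsection{The case of curves}
The next proof combines Riemann--Roch with strong approximation, as in \cite{Sal} and \cite{CT00}.

\begin{prop}\label{prop:curve}
Theorem~\ref{thm:suslin} holds for a smooth affine curve $B$.
\end{prop}
\begin{proof}
Let $y\in Z_0(B)$ vanish in every $Q(B_v)$. By Lemma~\ref{lem:move}, there is an effective divisor $D'$ on $B_K$, meeting every geometric component, such that $D=N(D')$ is supported on split points.

Let $\Sigma$ be a finite set of places containing the archimedean places, those ramified in $K$, and a finite place $v_0$ which splits in $K$. Enlarging $\Sigma$, we may assume that $\ov B$ has a smooth projective model $\mathcal B$ over $\sO_{k,\Sigma}$, that the closure $\partial$ of $\partial B$ is disjoint from the closures of $y$ and $D$, and that $a$ is a unit on $\mathcal B\setminus\partial$.

For $n\gg0$, let $H$ be the affine space of functions $h\in H^0(\ov B,\sO(y+nD))$ equal to $1$ on $\partial B$. Put $E(h)=\divf(h)+y+nD$. For $v\in\Sigma$, let $H_v\subset H(k_v)$ be the set of $h$ for which $E(h)$ is supported on split points. It is open, by continuity of roots, Krasner's lemma and the openness of norm groups.

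We claim that $H_v\neq\emptyset$ for $n\gg0$. This is clear if $v$ splits in $K$. Otherwise, write $y=E^+-E^-+\ell z$ in $H^S_0(B_v)$, with $E^\pm$ effective and supported on split points. Then
\[
y+nD=E^++(\ell-1)E^-+N\bigl(nD'+(z-E^-)_K\bigr),
\]
and Lemma~\ref{lem:move} proves the claim.

By Serre vanishing, for $n\gg0$ the sections of $\sO(y+nD)$ over $\mathcal B$ which equal $1$ on $\partial$ form a coset of an $\sO_{k,\Sigma}$-lattice in $H(k)$. By strong approximation away from $v_0$, one such section $h$ lies in $H_v$ for all $v\in\Sigma\setminus\{v_0\}$. Let $x$ be a point of $E(h)$. Its closure does not meet $\partial$, so $a(x)$ is a $\Sigma$-unit. Hence $\sA_{a(x)}$ splits at all places not above $\Sigma$. It also splits at the places above $\Sigma$, by the choice of $h$ and $v_0$. By the Albert--Brauer--Hasse--Noether theorem, $x$ is split. Thus $y=E(h)-nD$ vanishes in $Q(B)$.
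\end{proof}

\subsection{A rigidity lemma}
In this subsection, $W$ is affine with an \'etale map $\pi\colon W\to\A^M$. Let $\A^3$ have coordinates $(t,x_1,x_2)$. For an $r\times(r+1)$ matrix $\Theta$ of polynomials on $\A^3$, let $\Gamma(\Theta)$ be the zero scheme of its maximal minors. Given also a polynomial map $u\colon\A^3\to\A^M$, let $B(\Theta,u)$ be the normalization of the reduced union of the one-dimensional components of $\Gamma(\Theta)\times_{\A^M}W$. It is a smooth affine curve mapping to $W$.

Let $\Gamma\subset\A^3_F$ be a reduced curve on which $t$ is finite, and let $g\colon\Gamma\to W$ be a morphism. By the Hilbert--Burch and Quillen--Suslin theorems, the ideal $I$ of $\Gamma$ is generated by the maximal minors of a matrix $\Theta$ which presents $I$. Choose $u$ extending $\pi g$.

Let $\Theta'$ and $u'$ be polynomial lifts of $\Theta$ and $u$ over $F[[\eps]]$, and put $\Omega=F((\eps))$. Let $\wh O$ be the $\eps$-adic completion of the coordinate ring of $\Gamma(\Theta')$. The Hilbert--Burch complex of $\Theta'$ is exact modulo $\eps$, so $\wh O$ has no $\eps$-torsion. It is therefore free of finite rank over $F[t][[\eps]]$. As $\pi$ is \'etale, $g$ extends uniquely to a morphism $\Spec\wh O\to W$ lifting $u'$.

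\begin{lem}\label{lem:rigid}
Assume that $\Gamma(\Theta')_\Omega$ is a smooth curve at the points of $\Spec\wh O[1/\eps]$ lying over $t=0$ and $t=1$. These two fibers define divisors $D_0$ and $D_1$ on the $\Omega$-curve $B=B(\Theta',u')$, and $D_0-D_1\in\ell H^S_0(B)$.
\end{lem}
\begin{proof}
This is a variant of Suslin's rigidity argument. The Tate algebra $\Lambda=F[t][[\eps]][1/\eps]$ is a principal ideal domain. The $\Lambda$-algebra $\wh O[1/\eps]$ is generically \'etale, as $\Gamma$ is reduced. Its normalization is finite flat over $\Lambda$ and maps to $B$. It thus defines a divisor on $\ov B\times_\Omega\Spec\Lambda$ which avoids the boundary, and hence a $\Lambda$-point $\xi$ of the Picard scheme of $(\ov B,\partial B)$. We have $\xi(i)=[D_i]$ for $i=0,1$.

The point $\xi-\xi(0)$ lies in the generalized Jacobian $J$. Pulling back multiplication by $\ell$ gives a $J[\ell]$-torsor over $\Lambda$, with a marked point over $t=0$. Let $\Omega'/\Omega$ be a finite Galois extension over which $J[\ell]$ is a power of $\mu_\ell$. Since the residue characteristic is zero, every unit of $\Lambda\otimes\Omega'$ is a constant times an $\ell$-th power. So over $\Omega'$ the torsor has a section through the marked point. This section is unique, and hence descends to $\Omega$. Evaluating it at $t=1$ shows that $\xi(1)-\xi(0)\in\ell J(\Omega)$.
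\end{proof}

We shall return from $\Omega$ to $F$ by the following standard fact (cf.\ \cite[\S1]{Pop}): if $F$ is a local field, then the $F$-points are Zariski dense in any integral $F$-variety whose function field embeds in $F((\eps))$ over $F$. An equality in $Q(B)$ involves finitely many points, functions and norm equations. So it spreads out to such a variety and can be specialized.

\subsection{Relations on a single curve}
A relation in $Q(W)$ involves several curves, whose points cancel only after being mapped to $W$. The next result removes these cancellations.

\begin{prop}\label{prop:single}
Let $W$ be a smooth variety over a local field $F$, and let $y=\sum n_ww$ vanish in $Q(W)$. Then there are a smooth affine curve $C\to W$ and points $c_w\in C$ over the points $w$ of $y$, with $F(c_w)=F(w)$, such that $\sum n_wc_w$ vanishes in $Q(C)$.
\end{prop}
\begin{proof}
By Lemma~\ref{lem:etale}, we may assume that $W$ is affine and \'etale over $\A^M$. There are a smooth curve $\wt\Gamma$, a finite map $t\colon\wt\Gamma\to\A^1$ and a map $g\colon\wt\Gamma\to W$ such that $g_*(t^*0-t^*1)\equiv y$ modulo $\ell$ and split points. By adding constant components $w\times\A^1$, we arrange that $g_*t^*1\equiv0$ modulo $\ell$, and that $g_*t^*0$ contains the support of $y$.

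Let $n=\deg t$. We pull back along a polynomial which fixes $0$ and $1$ and has ramification index $n\cdot n!$ at both, and we normalize. This changes neither $n$ nor the cycles $g_*t^*i$ for $i=0,1$. Afterwards $t$ is \'etale over $0$ and $1$, and $g$ is constant to order $n$ at each point of these two fibers.

For $i\in\{0,1\}$, the completion of $\sO(\wt\Gamma)$ along $t=i$ is $\prod_wR_w[[t-i]]$. Here $R_w$ is an \'etale $F(w)$-algebra, whose degree $m_{i,w}\le n$ is the multiplicity of $w$ in $g_*t^*i$. Choose primitive elements $\lambda_w$ of $F(w)/F$ with distinct minimal polynomials, and generators $\theta_w$ of $R_w$ over $F(w)$. Choose $x_1\in\sO(\wt\Gamma)$ congruent to $\lambda_w+\theta_w(t-i)$ modulo $(t-i)^2$ in each factor. The completion of $F[t,x_1]$ along $t=i$ is then
\begin{equation}\label{eq:planar}
\prod_wF(w)[[t-i]][x_1-\lambda_w],
\end{equation}
and its $w$-th factor contains $(t-i)^nR_w[[t-i]]$.

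The ring $F[t,x_1]$ differs from $\sO(\wt\Gamma)$ over only finitely many other points of $\A^1$. The fibers of $\wt\Gamma$ over these points are curvilinear, hence monogenic. Choose $x_2\in(t^2-t)^n\sO(\wt\Gamma)$ generating them, and let $\Gamma=\Spec F[t,x_1,x_2]\subset\A^3$. This curve agrees with $\wt\Gamma$ away from $t=0,1$, and its completion along $t=i$ is \eqref{eq:planar}. So $g$ descends to $\Gamma$. The fiber of $\Gamma$ over $i$ has one point $\gamma_{i,w}$ over each $w$, with residue field $F(w)$ and length $m_{i,w}$.

At a singular point $\gamma$ of $\Gamma$, the ideal $I$ has local generators $f_1,f_2$ such that $df_1$ and $dt$ are independent at $\gamma$, while $df_2(\gamma)=0$. Choose $\nu\in\Hom(I,\sO_\Gamma)$ with $\nu(f_2)(\gamma)\ne0$ at all singular points. This first-order deformation is induced by $\Theta+\eps\Psi$ for some matrix $\Psi$ \cite[\S8]{Har}. Put
\[
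\Theta'=\Theta+\eps\,t(t-1)\Psi,\qquad u'=u .
\]
The fibers over $0$ and $1$, with their maps to $W$, do not move. At $\gamma$, the deformed generators satisfy $df_1'=df_1+O(\eps)$ and $df_2'=\pm\eps\,\nu(f_2)(\gamma)\,dt+O(\eps^2)$. So $\Gamma(\Theta')_\Omega$ is smooth at every $\gamma_{i,w}$.

By Lemma~\ref{lem:rigid}, the cycle $\sum m_{0,w}\gamma_{0,w}$ lies in $\ell H^S_0(B)$, where $B=B(\Theta',u)$. We have $m_{0,w}\equiv n_w$ modulo $\ell$ for every non-split $w$. Hence $\sum n_w\gamma_{0,w}=0$ in $Q(B)$. This proves the proposition over $\Omega$, and we conclude by specializing to $F$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:suslin}}
Let $y\in Z_0(W)$ vanish in every $Q(W_v)$. After replacing $W$ by $W\times\A^1$ and changing $y$ modulo $\ell$, we may assume that $y$ is the cycle of a reduced finite subscheme $Y\subset W$. By Lemma~\ref{lem:etale}, we may also assume that $W$ is affine, with an \'etale map $\pi\colon W\to\A^M$. Let $\Sigma$ be the finite set of places $v$ such that $Y_v$ has a non-split point.

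Fix $v\in\Sigma$, and let $Y'_v$ be the set of non-split points of $Y_v$. By Proposition~\ref{prop:single} and Lemma~\ref{lem:move}, the inclusion of $Y'_v$ lifts to a smooth affine curve $C\to W_v$, on which there is a function $h$, equal to $1$ on $\partial C$, such that $\divf(h)-Y'_v$ is supported on split points. Put $t=h/(h-1)$ and
\[
\Gamma_v=t^{-1}(\A^1)\ \sqcup\ (Y_v\setminus Y_v')\times\A^1 .
\]
This smooth curve is finite over $\A^1$ and maps to $W_v$. Its fiber over $0$ contains $Y_v$ as an open and closed subscheme. All other points of its fibers over $0$ and $1$ are split. Embed $\Gamma_v$ in $\A^3$ with first coordinate $t$, as in the preceding proof, and choose corresponding data $(\Theta_v,u_v)$. By adding identity blocks, we may assume that all $\Theta_v$ have the same size $r\times(r+1)$.

Fix a large integer $d$. Let $U$ be the $k$-variety of triples $(\Theta,u,p)$ such that:
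\begin{itemize}
\item $\Theta$ and $u$ have entries of degree at most $d$;
\item $p\colon Y\to\{t=0\}\subset\A^3$ is a closed immersion;
\item $\Theta$ has rank $r-1$ along $p$, and $u\circ p=\pi|_Y$.
\end{itemize}
If $R$ is the variety of $r\times(r+1)$ matrices of rank $r-1$, then $U$ is an affine space bundle over an open subset of $\Res_{Y/k}(\A^2\times R)$. So $U$ is smooth and $k$-rational, and it satisfies weak approximation. Our local data give points $s_v\in U(k_v)$. They lie in the open set $U^\circ$ on which $\Gamma(\Theta)$ is a smooth curve along $p$. For $s=(\Theta,u,p)\in U^\circ$, the map $p$ and the inclusion $Y\subset W$ lift $y$ to a cycle $y_s$ on $B_s=B(\Theta,u)$.

We claim that, for each $v\in\Sigma$, we have $y_s=0$ in $Q(B_s)$ for all $s$ in a non-empty open subset of $U^\circ(k_v)$. The ring $k_v[[\eps]]$ has infinite transcendence degree over $k_v$. So $s_v$ lifts to a $k_v[[\eps]]$-point $s'$ whose generic point is the generic point of $U_v$. We apply Lemma~\ref{lem:rigid} to $s'$; its hypothesis holds because $\Gamma_v$ is smooth. By uniqueness of \'etale lifts, the part of $D_0$ specializing to $Y_v$ is $y_{s'}$. Every other point of $D_0$ or $D_1$ specializes to a split point, so it is split by Hensel's lemma. Hence $y_{s'}=0$ in $Q(B_{s'})$.

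This equality spreads out over a $k_v$-variety $U'$ which dominates $U_v$ and whose function field lies in $k_v((\eps))$. After shrinking $U'$, the map $U'\to U_v^\circ$ is smooth, and the formation of $(B_s,y_s)$ commutes with specialization on $U'$. The image of $U'(k_v)$ is then non-empty and open, which proves the claim.

Choose $s\in U^\circ(k)$ lying in these open sets for all $v\in\Sigma$. For $v\notin\Sigma$, all points of $y_s$ over $k_v$ are split. So $y_s$ vanishes locally everywhere, and $y_s=0$ in $Q(B_s)$ by Proposition~\ref{prop:curve}. Therefore $y=0$ in $Q(W)$. \qed

\section{The characteristic map and twisted sheaves}\label{sec:symbol}
In this section we recall Bloch's description of $A_0(X)$, and we express its obstruction term by means of sheaves. Until the end of \S\ref{sec:key}, we work in the following setting:
\begin{itemize}
\item[$(\star)$] every $X_v$ has a zero-cycle of degree one, and $X_K$ is obtained from $\P^2_K$ or a Hirzebruch surface by successively blowing up $K$-points.
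\end{itemize}
We put $P=\Pic(X_K)=\Pic(\ov X)$ and $P_0=\Ker(N\colon P\to P)$.

\subsection{Bloch's exact sequence}\label{sec:bloch}
For any rational surface $X$, let $S=\Pic(\ov X)\otimes\G_m$ be its N\'eron--Severi torus. For $F\supset k$, there is a characteristic homomorphism $\Phi\colon A_0(X_F)\to H^1(F,S)$, compatible with restriction and corestriction. Its definitions by $K$-theory \cite{Bloch} and by torsors agree \cite{CTS}. In particular, the Brauer--Manin pairing on $A_0(X_v)$ is induced, up to sign, by $\Phi$ and cup product with $H^1(k_v,\Pic(\ov X))$. If $F$ is a local field or a number field, then $\Phi$ is injective \cite{CT83}.

Now assume $(\star)$. If $K_F$ is not a field, then $H^1(F,S)=0$. Suppose that $K_F$ is a field. Then $H^1(F,S)=\wh H^{-1}(G,P\otimes K_F^\times)$, and $\Phi$ has the following description, which makes sense on any smooth $F$-variety $V$. Let $\gamma$ be a cycle of codimension two with $\gamma_K=\partial\xi$, where $\xi$ is a sum of rational functions on divisors of $V_K$. Then
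\[
\Phi(\gamma)=[(\sigma-1)\xi]\in\wh H^{-1}(G,H^1(V_K,\sK_2)).
\]
This construction commutes with flat pull-back.

Let $M_F=K_2(K_F(X))/K_2(K_F)$, and let $\sZ$ be the kernel of the divisor map on $\bigoplus_CK_F(C)^\times$, where $C$ runs over the integral curves in $X_{K_F}$. By $(\star)$, the Gersten complex gives exact sequences
\[
0\to M_F\to\sZ\to P\otimes K_F^\times\to0,\qquad
0\to\sZ\to\bigoplus_CK_F(C)^\times\to Z_0(X_{K_F})^{\deg 0}\to0 .
\]
By Hilbert's Theorem~90, they yield Bloch's exact sequence
\begin{equation}\label{eq:bloch}
A_0(X_F)\xrightarrow{\ \Phi\ }H^1(F,S)\xrightarrow{\ \delta\ }\wh H^0(G,M_F).
\end{equation}

For $\nu\in P_0$ and $a\in F^\times$, let $\langle\nu,a\rangle\in H^1(F,S)$ be the class of $\nu\otimes a$. It vanishes if $a$ is a norm from $K_F$. Choose a divisor $D$ in the class $\nu$, and $f_\nu\in k(X)^\times$ with $\divf(f_\nu)=N(D)$. With a suitable sign convention for the tame symbol, we have
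\begin{equation}\label{eq:delta}
\delta\langle\nu,a\rangle=\{a,f_\nu\}.
\end{equation}
If $F$ is local and $a$ is not a norm, then $\nu\mapsto\langle\nu,a\rangle$ induces an isomorphism $\wh H^{-1}(G,P)\cong H^1(F,S)$, by the Tate--Nakayama theorem.

By Suslin \cite[Thm.~3.6]{Sus}, the map $K_2(F(X))/K_2(F)\to M_F$ is injective. So for $\xi\in K_2(F(X))$,
\begin{equation}\label{eq:norm}
\xi=0\ \text{in}\ \wh H^0(G,M_F)\iff\xi\in\Cor K_2(K_F(X))+K_2(F).
\end{equation}

\begin{lem}\label{lem:nrd}
Let $F$ be a local field, and let $a\in F^\times$ not be a norm from $K_F$. If $\langle\nu,a\rangle$ lies in the image of $\Phi$, then $f_\nu$ or $-f_\nu$ is a reduced norm from $\sA_a\otimes F(X)$.
\end{lem}
\begin{proof}
By \eqref{eq:bloch}--\eqref{eq:norm} and the projection formula, the class $\psi\cup(a)\cup(f_\nu)$ in $H^3(F(X),\mu_\ell^{\otimes2})$ comes from $H^3(F,\mu_\ell^{\otimes2})$. This group is zero if $F$ is $p$-adic, and it is generated by $\psi\cup(a)\cup(-1)$ if $F=\mathbb R$. For an algebra $A$ of prime degree, the kernel of $f\mapsto[A]\cup(f)$ is the group of reduced norms, by Merkurjev--Suslin \cite[Thm.~12.2]{MS}.
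\end{proof}

\subsection{Twisted sheaves}
Let $W$ be a $k$-scheme with a unit $a$. A \emph{twisted sheaf} is a coherent left $\sA_a$-module on $X\times W$. Equivalently, it is a coherent sheaf $\sE$ on $(X\times W)_K$ with a $\sigma$-linear automorphism $\tau$ such that $\tau^\ell=a$. We write $\sA$ for the free module of rank one. A coherent sheaf $\sF$ on $X_K$ defines, for every $a$, the induced twisted sheaf
\[
I(\sF)=\sA_a\otimes_K\sF=\bigoplus_{j=0}^{\ell-1}\tau^j\sF .
\]

Over a field, we call $\sE$ \emph{admissible} if it is torsion-free, generically free over $\sA$ of some rank $n\ge1$, and has trivial determinant as a sheaf on $X_K$. A \emph{family} over $W$ is a $W$-flat twisted sheaf with admissible fibers. If $\sF$ is non-zero and torsion-free, with $c_1(\sF)\in P_0$, then $I(\sF)$ is a family over $\G_m=\Spec k[a^{\pm1}]$.

Let $\sE$ be a family over a field or a smooth curve $W$. The map $((-1)^{\ell-1}a)^{-n}\tau$ is a descent datum on $\det\sE$, and it defines a line bundle $\Delta(\sE)$ on $X\times W$. This bundle is trivial on the fibers, so it comes from $W$. A generic $\sA$-basis $e=(e_1,\dots,e_n)$ of $\sE$ gives a rational section
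\[
\omega_e=\bigwedge_{i=1}^n\bigl(e_i\wedge\tau e_i\wedge\dots\wedge\tau^{\ell-1}e_i\bigr)
\]
of $\Delta(\sE)$. A change of basis multiplies $\omega_e$ by the reduced norm of the transition matrix.

\subsection{The symbol of a twisted sheaf}
Put
\[
\mathcal N=K_2(k(X))/\bigl(\Cor K_2(K(X))+K_2(k)\bigr).
\]
This group is killed by $\ell$. We shall use the following consequence of the projection formula. Let $E/k(X)$ be a finite extension and let $a,b\in E^\times$. If $a$ is a norm from $K_E$, then
\begin{equation}\label{eq:proj}
\Cor_{E/k(X)}\{a,b\}=0\quad\text{in }\mathcal N .
\end{equation}

Let $\sE$ be an admissible sheaf over a finite extension $k'/k$, and let $s$ be a generator of $\Delta(\sE)$. We define
\[
\alpha(\sE)=\Cor_{k'/k}\{a,\omega_e/s\}\in\mathcal N .
\]
Reduced norms are products of norms from splitting fields. So by \eqref{eq:proj}, the class $\alpha(\sE)$ does not depend on $e$. It is also independent of $s$, it vanishes if $\sA_a$ is split, and it does not change when $\sE$ is replaced by a twisted subsheaf of finite colength. For $a\in k^\times$ and $c_1(\sF)=\nu\in P_0$, a generic basis of $\sF$ shows that
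\begin{equation}\label{eq:alpha}
\alpha(I(\sF))=\{a,f_\nu\}.
\end{equation}

\begin{prop}\label{prop:recip}
Let $\sE$ be a family over a smooth $k$-variety $W$. Then $w\mapsto\alpha(\sE_w)$ induces a homomorphism $Q(W)\to\mathcal N$.
\end{prop}
\begin{proof}
Only the relations defining $H^S_0(W)$ need to be checked. So let $W=C$ be a connected smooth curve, and let $h\in k(C)^\times$ be equal to $1$ on $\partial C$. Put $E=k(X)$. The restriction of $\sE$ to the curve $C_E$ is a locally free $\sA_a$-module. Choose a generic basis $e$ which is a basis at the points of $\divf(h)$. Choose a rational section $s$ of $\Delta(\sE)$, pulled back from $C$, which generates at these points. Put $\rho=\omega_e/s\in E(C)^\times$.

By Weil reciprocity, the norms to $E$ of the residues of $\{h,a,\rho\}\in K_3^M(E(C))$ add up to zero. The residues on $\partial C$ vanish, since $h=1$ there. The points $c$ of $\divf(h)$ contribute $\sum_c\ord_c(h)\,\alpha(\sE_c)$. Any other closed point $x$ of $C_E$ contributes
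\[
\pm\bigl(\ord_x(\omega_e)-\ord_x(s)\bigr)\Cor_{E(x)/E}\{a(x),h(x)\}.
\]
If $\ord_x(s)\ne0$, then $x$ comes from $C$, and this term lies in $K_2(k)$. Suppose that $\ord_x(s)=0$. If $\sA_{a(x)}$ is split, the term vanishes in $\mathcal N$ by \eqref{eq:proj}. Otherwise $\sA_{a(x)}$ is a division algebra. The valuation at $x$ of every reduced norm is then divisible by $\ell$, so $\ell\mid\ord_x(\omega_e)$, and the term vanishes again. Hence $\sum_c\ord_c(h)\,\alpha(\sE_c)=0$.
\end{proof}

\section{Twisted sheaves over local fields}\label{sec:local}
The goal of this section is to join certain induced sheaves by chains of families. We fix a local field $F$ and an element $a\in F^\times$ which is not a norm from $K_F$. Thus $K_F$ is a field and $A=\sA_a$ is a division algebra. A finite extension of $F$ splits $A$ exactly when its degree is divisible by $\ell$.

A \emph{link} from $\sE$ to $\sE'$ is a family over a smooth affine curve $C$ whose fibers at two rational points $c,c'$ are isomorphic to $\sE,\sE'$, where $c=c'$ in $Q(C)$. Any family over $\A^1$ links its fibers at $0$ and $1$. In this section, the unit $a$ is constant along all links.

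Let $\sim$ be the equivalence relation on admissible sheaves generated by links and by $\sE\sim\sE\oplus\sA$. Let $\approx$ be the finer relation obtained by allowing only links over $\A^1$. Both are compatible with direct sums and with finite extensions of $F$.

\subsection{Chains of affine lines}
For a twisted sheaf $T$ of finite length, let $J(T)$ be the kernel of a surjection $\sA^r\to T$.

\begin{lem}\label{lem:J}
If $\sE$ is admissible and $\varphi\colon\sE\to T$ is surjective, then $\Ker\varphi\approx\sE\oplus J(T)$. Up to $\approx$, the sheaf $J(T)$ depends only on $T$, and it is the direct sum of the $J(T_i)$, where $T_i$ runs over the composition factors of $T$.
\end{lem}
\begin{proof}
Let $\varphi'\colon\sA^r\to T$ define $J(T)$. The kernel of the surjection $((1-t)\varphi,t\varphi')$ is a family over $\A^1$, with fibers $\Ker\varphi\oplus\sA^r$ and $\sE\oplus J(T)$. This also shows that $J(T)$ is well defined. Scaling an extension class gives a flat deformation over $\A^1$ from an extension to the corresponding direct sum. Its support is affine, so it is a quotient of a free module, and the kernel is a family.
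\end{proof}

\begin{lem}\label{lem:lattice}
Let $\nu,\nu'\in P_0$, and assume that $\langle\nu-\nu',a\rangle$ lies in the image of $\Phi$. Then there are twisted sheaves $T,T'$ of finite length such that
\[
I(\sO(\nu))\oplus J(T)\approx I(\sO(\nu'))\oplus J(T').
\]
\end{lem}
\begin{proof}
Write $V=I(\sO(\nu))$ and $V'=I(\sO(\nu'))$. By Lemma~\ref{lem:nrd}, the function $f_\nu/f_{\nu'}$ is a constant times a reduced norm. So we can identify the generic fibers of $V$ and $V'$, as modules over $A\otimes F(X)$, in such a way that $\Delta(V)=\Delta(V')$.

Let $x$ be a point of codimension one of $X_F$. The ring $A\otimes\sO_x$ has a unique simple module $\Sigma_x$. Since the determinants agree, the lattices $V_x$ and $V'_x$ have the same colength in $V_x+V_x'$. They are equal for almost all $x$.

Call two distinct lattices \emph{adjacent} if both have colength one in a third. We claim that two sublattices $L,L'$ of the same colength $m$ in a lattice $L_0$ are joined by a chain of adjacent lattices. This is clear for $m\le1$. For $m\ge2$, choose $L_1\supset L$ and $L_2\supset L'$ of colength one in $L_0$, and choose $L_3\subset L_1\cap L_2$ of colength $m$ in $L_0$. Induction, applied in $L_1$ and in $L_2$, joins $L_3$ to $L$ and to $L'$.

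A system of lattices which agrees with $(V_x)$ for almost all $x$ defines a reflexive twisted sheaf. By the claim and Lemma~\ref{lem:J}, it is therefore enough to treat two distinct sheaves
\[
V_i=\Ker(\varphi_i\colon V_0\to\Sigma_x),\qquad i=1,2,
\]
where $V_0$ is reflexive, $\Sigma_x$ is viewed as a constant sheaf on the closure of $x$, and $\varphi_i$ is surjective at $x$.

Let $\sE$ be the kernel of $(1-t)\varphi_1+t\varphi_2\colon V_0[t]\to\Sigma_x[t]$. The image of this map has no $F[t]$-torsion, so it is flat over $\A^1$. Hence $\sE$ is flat and its fibers are subsheaves of $V_0$. As $V_1\neq V_2$, the map $(\varphi_1,\varphi_2)$ is surjective at $x$, and so our map is surjective along $x\times\A^1$. It follows that the fibers of $\sE$ at $0$ and $1$ are subsheaves of finite colength in $V_1$ and $V_2$. We conclude by Lemma~\ref{lem:J}.
\end{proof}

\subsection{Zero-cycles over a splitting field of $A$}
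To control the modules $T$ and $T'$, we need the following fact.

\begin{prop}\label{prop:splitcycles}
Let $L/F$ be a finite extension of degree divisible by $\ell$. Every class in $A_0(X_L)$ is represented by a cycle in which each point of degree prime to $\ell$ over $L$ has multiplicity divisible by $\ell$.
\end{prop}
\begin{proof}
If $K_L$ is not a field, then $A_0(X_L)=0$. So assume that $K_L$ is a field, and choose a non-norm $b\in L^\times$. In this proof, sheaves are twisted by $b$. Let $z\in A_0(X_L)$, and write $\Phi(z)=\langle\nu,b\rangle$. Let $D$ be a divisor on $X_K$ of class $\nu$ with $N(D)=\divf(f_\nu)$.

Let $Y$ be the $L$-form of $\P^{\ell-1}$ such that $\sO(1)$ on $Y_K$ has a $\sigma$-linear automorphism $\tau$ with $\tau^\ell=b^{-1}$. Let $H\subset Y_K$ be the hyperplane defined by a section $s$, and let $p\colon(X\times Y)_K\to X\times Y$ be the projection. For a twisted sheaf $\sE$, the sheaf $\sE\boxtimes\sO(1)$ descends to a sheaf $\sE_Y$ on $X\times Y$. This functor is exact, and $I(\sF)_Y=p_*(\sF\boxtimes\sO(1))$.

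By Lemma~\ref{lem:lattice} over $L$ and the homotopy invariance of $K_0$, there are twisted sheaves $T,T'$ of finite length such that
\begin{equation}\label{eq:K0}
p_*\bigl(u\boxtimes[\sO(1)]\bigr)=[T_Y]-[T'_Y],\qquad u=[\sO(D)]-1 .
\end{equation}
The cycle of $T_Y$ is $z_T\times Y$ for a zero-cycle $z_T$ on $X_L$. If $T$ is simple and supported at $x$, then $z_T=x$ when $\ell\mid\deg x$, and $z_T=\ell x$ otherwise. So $z'=z_T-z_{T'}$ is a cycle of the required kind.

A class in $K_0$ supported in codimension two, with cycle $\gamma$, has $c_1=0$ and $c_2=-\gamma$. Write $[\sO(1)]=1+[\sO_H(1)]$ and take $c_2$ in \eqref{eq:K0}. We obtain
\begin{equation}\label{eq:c2}
p_*(D\times H)=(q+z')\times Y\quad\text{in }\CH^2(X\times Y),
\end{equation}
where $q\in\CH_0(X)$ is the second Chern class of the push-forward of $u$ from $X_K$ to $X$.

We now compute $\Phi$ on the left side. Put $w_j=\tau^js/s$. Then $\divf(w_j)=\sigma^jH-H$, $\sigma w_j=w_{j+1}/w_1$, and $w_\ell=b^{-1}$. The element
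\[
\xi=(X\times H,f_\nu)+\sum_{j=0}^{\ell-1}(\sigma^jD\times Y,w_j)
\]
satisfies $\partial\xi=\sum_j\sigma^jD\times\sigma^jH$, and
\[
(\sigma-1)\xi=(\divf w_1,f_\nu)-(\divf f_\nu,w_1)+(D\times Y,b^{-1}).
\]
The first two terms form a tame symbol. So $p_*(D\times H)$ dies over $K$, and its image under $\Phi$ is the class of $\nu\otimes b^{-1}$. The $G$-module $P\otimes K_L^\times$ is a direct summand of $H^1((X\times Y)_K,\sK_2)=(P\oplus\Z H)\otimes K_L^\times$. Hence \eqref{eq:c2} shows that $q+z'$ has degree zero, and that $\Phi(q+z')=-\langle\nu,b\rangle$. Since $\Phi$ is injective, $z=-q-z'$.

It remains to show that $q\in\ell\CH_0(X_L)$. We have $\deg q=-\deg z'\equiv0$ modulo $\ell$. Let $z_0\in\CH_0(X_F)$ have degree one. Then $\Phi(q-\deg(q)z_0)=\langle\mu,a\rangle$ over $F$, for some $\mu\in P_0$. This class dies over $L$, because $L$ splits $A$. Therefore $q=\deg(q)z_0$ in $\CH_0(X_L)$.
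\end{proof}

\subsection{Removing the modules of finite length}
Fix a point $x_*\in X(K)$, and let $\fm\subset\sO_{X_K}$ be its ideal sheaf.

\begin{prop}\label{prop:link}
Let $\nu,\nu'\in P_0$, and assume that $\langle\nu-\nu',a\rangle$ lies in the image of $\Phi$. Then there are integers $\mu,\mu'\ge0$ and a finite extension $F_1/F$ of degree prime to $\ell$ over which
\[
I(\sO(\nu)\oplus\fm^{\oplus\mu})\sim I(\sO(\nu')\oplus\fm^{\oplus\mu'}).
\]
Moreover, $\mu-\chi(\sO(\nu))=\mu'-\chi(\sO(\nu'))$.
\end{prop}
\begin{proof}
Take $T,T'$ from Lemma~\ref{lem:lattice}. Choose a finite Galois extension of $F$ containing $K_F$, the residue fields of the supports of $T$ and $T'$, and the residue field of a point of $X_F$ of degree prime to $\ell$. Let $F_1$ be the fixed field of a Sylow $\ell$-subgroup. From now on we work over $F_1$. Then $A$ is still a division algebra, there is a rational point $x_0\in X(F_1)$, and the points supporting $T$ and $T'$ have $\ell$-power degree.

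Let $L/F_1$ be a non-trivial extension of $\ell$-power degree. For $y\in X(L)$, let $T_{L,y}$ be the twisted sheaf obtained by pushing forward the simple $A\otimes L$-module along $y$. We claim that
\begin{equation}\label{eq:points}
J(T_{L,y})\sim J(T_{L,x_0}).
\end{equation}

Let $R=\Res_{L/F_1}X_L$, so that $R(F_1)=X(L)$. The Weil transfer sends a zero-cycle on $X_L$ to the zero-cycle on $R$ which is geometrically the product of its conjugates. It respects rational equivalence, by Karpenko \cite{Kar}. By Proposition~\ref{prop:splitcycles}, the point $y$ is rationally equivalent to $x_0+z$, where the points of $z$ of degree prime to $\ell$ have multiplicities divisible by $\ell$. So $y\in R(F_1)$ is rationally equivalent to the Weil transfer of $x_0+z$.

Consider a closed point of $R$ whose residue field $F_2$ has degree prime to $\ell$ over $F_1$. It corresponds to a point of $X$ over the field $L\otimes_{F_1}F_2$. This lies over a closed point of $X_L$ of degree prime to $\ell$. If the latter has multiplicity $m$ in $x_0+z$, then our point of $R$ has multiplicity $m^{[L:F_1]}\equiv m$ modulo $\ell$ in the Weil transfer. All other closed points of $R$ are split. Hence $y=x_0$ in $Q(R)$.

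By Proposition~\ref{prop:single}, there is a smooth affine curve $C\to R$ with rational points $c,c'$ over $y,x_0$ such that $c=c'$ in $Q(C)$. The modules $T_{L,y}$ form a flat twisted sheaf over $R$ whose support is finite over $R$. Its pull-back to $C$ is a quotient of a free module, and the kernel is a link. This proves \eqref{eq:points}.

Let $T_0$ be the module $A$ placed at $x_0$. Then $T_{L,x_0}$ is a direct sum of copies of $T_0$. Each composition factor of $T$ or $T'$ has the form $T_{L,y}$: take for $L$ the residue field of its support, or $L=K_{F_1}$ if the support is a rational point. Finally, $I(\fm)=J(T_{L,x_*})$ for $L=K_{F_1}$, so $I(\fm)\sim J(T_0)$. By Lemma~\ref{lem:J} and \eqref{eq:points}, both $J(T)$ and $J(T')$ are thus equivalent to direct sums of copies of $I(\fm)$. This gives the first assertion.

The integer $\chi(\sE)/\ell-\mathrm{rank}_{\sA}(\sE)$, with $\chi$ computed over $K_{F_1}$, is constant in all the families we have used. It is unchanged when $\sA$ is added. On $I(\sO(\nu)\oplus\fm^{\oplus\mu})$ it equals $\chi(\sO(\nu))-1-\mu$, which gives the second assertion.
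\end{proof}

\section{A smooth parameter space}\label{sec:quot}
To apply Theorem~\ref{thm:suslin}, we must place all the local links in one smooth $k$-variety. In this section, the unit $a$ may vary along a link.

\subsection{Unobstructed sheaves}
Over an algebraically closed field with a chosen embedding of $K$, a twisted sheaf $\sE$ is determined by its component $\sE^\flat$ on the corresponding copy of $X$. We call $\sE$ \emph{unobstructed} if $\Hom(\sE^\flat,\sE^\flat\otimes\omega_X)=0$. By Serre duality, this means that $\Ext^2(\sE^\flat,\sE^\flat)=0$. We remove obstructions by general elementary modifications, a device due to Artamkin \cite{Art}.

\begin{lem}\label{lem:unobs}
Let $\sE_1,\dots,\sE_m$ be unobstructed admissible sheaves over $k$. Suppose we are given finitely many chains of links, each defined over a local field $F$ with $K_F$ a field, and each joining two of the $\sE_i$. After replacing the $\sE_i$ by twisted subsheaves of finite colength defined over $k$, the same pairs are joined over the same fields by chains of links all of whose fibers are unobstructed.
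\end{lem}
\begin{proof}
We use points $x\in X(K)$ with $\ell$ distinct conjugates, such that all the given sheaves and families are locally free along these conjugates. The locus to be avoided has dimension at most one. Since $\Res_{K/k}X_K$ is $k$-rational, such points are Zariski dense. We always choose them with disjoint Galois orbits.

Let $\sE$ be one of the families, over a curve $C$. Its restriction to $x$ is a vector bundle of rank at least two on the affine curve $C_K$. This bundle has nowhere vanishing linear forms $\lambda$, and we can take $\lambda$ general at any given geometric point. Imposing $\lambda=0$ at $x$, and the $\tau$-translates of this condition at the conjugates of $x$, defines a new family $\sE'\subset\sE$.

At a geometric point $c$ of $C$, every map $\sE_c'^\flat\to\sE_c'^\flat\otimes\omega_X$ extends to a map $\varphi\colon\sE_c^\flat\to\sE_c^\flat\otimes\omega_X$, and $\varphi(x)$ preserves the hyperplane $\Ker\lambda$. As $H^0(X,\omega_X)=0$, a non-zero $\varphi$ is not scalar at a general point. So a suitable choice of $(x,\lambda)$ lowers the dimension of the space of such maps at $c$, and no choice raises it anywhere. The obstructed locus is closed in $C$. By noetherian induction, there is a finite set $\mathcal X(\sE)$ of points, with linear forms, for which all fibers of the modified family are unobstructed.

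Let $\mathcal X$ be the disjoint union of the sets $\mathcal X(\sE)$ over all the given families. Modify each family $\sE$ at all points of $\mathcal X$, using the chosen forms on $\mathcal X(\sE)$ and arbitrary nowhere vanishing forms elsewhere. Modify each $\sE_i$ at all points of $\mathcal X$ using forms defined over $K$, and put $\mathcal X(\sE_i)=\emptyset$.

At a junction between consecutive terms $\sE$ and $\sE''$ of a chain, including its two ends, we now have two modifications of the same sheaf. Any two non-zero linear forms are joined by at most two affine lines avoiding zero. We first move the forms outside $\mathcal X(\sE)$ in this way, and then those on $\mathcal X(\sE)$. During the first stage the good forms on $\mathcal X(\sE)$ are in place, and during the second stage those on $\mathcal X(\sE'')$ are. So these additional links over $\A^1$ have unobstructed fibers.
\end{proof}

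\subsection{The Quot scheme}
\begin{prop}\label{prop:quot}
In the situation of Lemma~\ref{lem:unobs}, let $a_i\in k^\times$ be the unit by which $\sE_i$ is twisted. There are a smooth $k$-variety $W$, a unit $a\in\sO(W)^\times$, a family $\sE$ over $W$, and points $w_i\in W(k)$ such that:
\begin{enumerate}
\item $a(w_i)=a_i$ and $\alpha(\sE_{w_i})=\alpha(\sE_i)$;
\item $w_i=w_j$ in $Q(W_F)$ whenever one of the given chains joins $\sE_i$ to $\sE_j$ over $F$.
\end{enumerate}
\end{prop}
\begin{proof}
By Lemma~\ref{lem:unobs}, we may assume that all fibers of all links are unobstructed; this does not change $\alpha(\sE_i)$. Fix an ample line bundle $\sO(1)$ on $X$. Choose $d$ so large that each $\sE_i$ and each link is a quotient of a finite direct sum of copies of $\sA(-d)$, and that all their fibers have vanishing $H^1$ after twisting by $\sO(d)$. Let $\sA(-d)^q$ be the direct sum of all these modules. Thus each $\sE_i$ and each link is a quotient of its own block of $\sA(-d)^q$.

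Consider the scheme over $\G_m=\Spec k[a^{\pm1}]$ which parametrizes $\sA_a$-module quotients of $\sA_a(-d)^q$ with one of the finitely many Hilbert polynomials that occur. Let $W$ be the open subscheme on which the quotient $\sE$ is admissible and unobstructed, and $H^1(\sE(d))=0$. Locally for the \'etale topology on $\G_m$, Morita equivalence identifies $W$ with an open subscheme of an ordinary Quot scheme. If $\sK$ is the kernel of the quotient map, then the obstruction group $\Ext^1(\sK^\flat,\sE^\flat)$ injects into $\Ext^2(\sE^\flat,\sE^\flat)=0$. So $W$ is smooth.

The sheaves $\sE_i$ give points $w_i\in W(k)$, and each link over $C$ gives a morphism $C\to W_F$. At a junction we have two surjections $\varphi,\varphi'$ onto the same sheaf, defined on different blocks. Then $(1-t)\varphi+t\varphi'$ is surjective for all $t$, and it defines an affine line in $W_F$ through the two corresponding points. This proves (2).
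\end{proof}

\section{Proofs of the main results}\label{sec:proofs}
We now combine the preceding sections, and then deduce the results stated in the introduction.

\subsection{The key theorem}\label{sec:key}
\begin{thm}\label{thm:key}
Assume $(\star)$. If $c\in H^1(k,S)$ lies in $\Phi(A_0(X_v))$ for every place $v$, then $c$ lies in $\Phi(A_0(X))$.
\end{thm}
\begin{proof}
We first write $c$ in a convenient form. For a place $v$ which does not split in $K$, choose $b_v\in k_v^\times$ such that $\sA_{b_v}$ has invariant $1/\ell$. Use $\nu\mapsto\langle\nu,b_v\rangle$ to identify $\wh H^{-1}(G,P)$ with $H^1(k_v,S)$. Global Tate--Nakayama duality gives an exact sequence
\begin{equation}\label{eq:TN}
0\to H^1(k,S)\to\bigoplus_{v\ \text{non-split}}\wh H^{-1}(G,P)\xrightarrow{\ \sum\ }\wh H^{-1}(G,P).
\end{equation}
The first map is injective because $G$ is cyclic, so that it is the decomposition group of some place.

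Choose distinct non-split places $v_1,\dots,v_m$, with $m\geq 2$ even, outside which $c$ is trivial. Write $c_{v_i}=\langle\eta_i,b_{v_i}\rangle$ with $\eta_i\in P_0$. By \eqref{eq:TN}, we may change $\eta_m$ by an element of $(\sigma-1)P$ so that $\sum\eta_i=0$. Put $\nu_i=\eta_1+\dots+\eta_i$, and read all indices modulo $m$.

By class field theory, there is $a_i\in k^\times$ such that $\sA_{a_i}$ has invariant $(-1)^i/\ell$ at $v_i$, invariant $(-1)^{i+1}/\ell$ at $v_{i+1}$, and splits elsewhere. Comparing local components, we find
\begin{equation}\label{eq:c}
c=\sum_{i=1}^m(-1)^i\langle\nu_i,a_i\rangle .
\end{equation}

For integers $n\gg\mu\gg0$, put $\mu_i=\mu+\chi(\sO(\nu_i))$ and
\[
\sF_i=\sO(\nu_i)\oplus\fm^{\oplus\mu_i}\oplus\sO^{\oplus(n-1-\mu_i)} .
\]
Let $\sE_i$ be the sheaf $I(\sF_i)$, twisted by $a_i$. It is unobstructed. Indeed, $\sE_i^\flat$ has finite colength in a direct sum of line bundles with classes in $P_0$. For $\nu\in P_0$, the norm of a non-zero section of $\omega_X(\nu)$ would be a non-zero section of $\omega_X^{\otimes\ell}$, which is impossible.

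Over $k_{v_i}$, the algebras $\sA_{a_{i-1}}$ and $\sA_{a_i}$ have the same invariant, so $a_i/a_{i-1}$ is a norm. In $H^S_0(\G_m)$ we have $[a_i]-[a_{i-1}]=[a_i/a_{i-1}]-[1]$, which is a difference of split points. Hence the family $I(\sF_{i-1})$ over $\G_m$ is a link from $\sE_{i-1}$ to the sheaf $I(\sF_{i-1})$ twisted by $a_i$. Moreover, the class $\langle\nu_i-\nu_{i-1},a_i\rangle=(-1)^ic_{v_i}$ lies in the image of $\Phi$. We apply Proposition~\ref{prop:link}, and add copies of $I(\fm)$ and $\sA$ to the resulting families. For $n\gg\mu\gg0$, this shows that $\sE_{i-1}$ and $\sE_i$ are joined by a chain of links over an extension $F_i/k_{v_i}$ of degree prime to $\ell$.

Let $W$, $a$ and $w_i$ be given by Proposition~\ref{prop:quot}, and put $y=\sum_i(-1)^iw_i$. At a place other than the $v_i$, all the points $w_j$ are split. At $v_i$, all of them are split except $w_{i-1}$ and $w_i$, and these two are equal in $Q(W_{F_i})$. Taking the norm shows that they are equal in $Q(W_{v_i})$, since this group is killed by $\ell$. Thus $y$ vanishes in $Q(W_v)$ for every $v$.

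By Theorem~\ref{thm:suslin}, we have $y=0$ in $Q(W)$. Proposition~\ref{prop:recip} and \eqref{eq:alpha} now give
\[
\sum_{i=1}^m(-1)^i\{a_i,f_{\nu_i}\}=0\quad\text{in }\mathcal N .
\]
By \eqref{eq:delta}, \eqref{eq:norm} and \eqref{eq:c}, this says that $\delta(c)=0$. The theorem follows from \eqref{eq:bloch}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}\label{sec:pfmain}
Let $K$ be the splitting field of $\Pic(\ov X)$, and let $k_1\subset K$ be the fixed field of a Sylow $\ell$-subgroup of $G_X$. Then $[k_1:k]$ is prime to $\ell$, and $[K:k_1]\in\{1,\ell\}$. If $K=k_1$, then $H^1(F,S)\{\ell\}=0$ for all $F\supset k$, and there is nothing to prove.

Assume that $[K:k_1]=\ell$. We check that $X_{k_1}$ satisfies $(\star)$. Exceptional curves are determined by their classes, so they can be contracted successively over $K$. This leads to a form of $\P^2$ or of a Hirzebruch surface. The local zero-cycles of degree one make $\Br(K)\to\Br(X_K)$ injective. So every geometric divisor class is defined over $K$, and the form is trivial.

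By restriction and corestriction, \eqref{eq:TN} and Theorem~\ref{thm:key} over $k_1$ give two facts over $k$. First, $H^1(k,S)\{\ell\}$ injects into $\bigoplus_vH^1(k_v,S)$. Second, an element of $H^1(k,S)\{\ell\}$ which is everywhere locally in the image of $\Phi$ lies in $\Phi(A_0(X)\{\ell\})$. The first fact and the injectivity of $\Phi$ prove exactness on the left.

Now let $(z_v)\in\bigoplus_vA_0(X_v)\{\ell\}$ be orthogonal to $\Br(X)/\Br(k)=H^1(k,\Pic(\ov X))$. By Poitou--Tate duality for $S$, the family $(\Phi(z_v))$ comes from a class $c\in H^1(k,S)\{\ell\}$. By the second fact, $c=\Phi(z)$ with $z\in A_0(X)\{\ell\}$. As $\Phi$ is injective over each $k_v$, the class $z$ maps to $(z_v)$. \qed

\subsection{Proof of Corollary~\ref{cor:E}}
A zero-cycle of degree one splits the complex of conjecture (E) into the direct sum of \eqref{eq:E0} and the corresponding complex for $\Spec k$. The latter is exact by class field theory. This proves (1).

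In (2), the fibers over the closed points of a dense open subset are del Pezzo surfaces of degree one. Their groups $G_X$ are subquotients of the group attached to the generic fiber, so they satisfy (E) by (1). By \cite[Cor.~8.4]{HW}, conjecture (E) passes from such fibers to the total space of a fibration over $\P^n_k$ with rationally connected generic fiber. \qed

\subsection{Proof of Theorem~\ref{thm:generic}}
Let $z\in A_0(X_v)\{\ell\}$ be non-zero. A Sylow $\ell$-subgroup $H$ of the decomposition group at $v$ then has order $\ell$. Let $k_1$ be its fixed field. There is a place $w$ of $k_1$ above $v$ whose local degree is prime to $\ell$. The restriction $z_w$ of $z$ defines a linear form $\varphi$ on
\[
\Br(X_{k_1})/\Br(k_1)=H^1(H,E_8).
\]
Here we use that $\Pic(\ov X)=E_8\oplus\Z\omega_X$.

The centralizer $C$ of $H$ in $W(E_8)$ acts on $k_1$, compatibly with the Brauer--Manin pairings. We claim that $\varphi$ is killed by an element $\sum n_gg\in\Z[C]$ with $\sum n_g$ prime to $\ell$. If $\ell$ is odd, take the sum of the identity and the central element $-1\in W(E_8)$.

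Suppose that $\ell=2$. The generator of $H$ acts as $-1$ on a parabolic root sublattice $R\subset E_8$, and trivially on $R^\perp$. The lattice $R$ is a sum of copies of $A_1$ and at most one of $D_4$, $D_6$, $E_7$, $E_8$. As $E_8$ is unimodular, we have $H^1(H,E_8)=R/2R^*$, where $R^*$ is the dual lattice. The summands $A_1$ contribute nothing, and the inner product modulo $2$ is non-degenerate on this quotient. A non-zero $W(R)$-submodule therefore contains a root of the remaining component, as one sees by applying a reflection. It then contains all such roots, and so it is everything. Thus $H^1(H,E_8)$ is either zero or an irreducible $C$-module of dimension at least two. The module generated by $\varphi$ has no trivial quotient, so the annihilator of $\varphi$ in $\mathbb F_2[C]$ is not contained in the augmentation ideal. This proves the claim.

By Theorem~\ref{thm:main} over $k_1$, the family $\sum n_g\,g(z_w)$ comes from $A_0(X_{k_1})$. Its norm to $k$ has component $(\sum n_g)[k_{1,w}:k_v]\,z$ at $v$, and is zero at the other places. The coefficient is prime to $\ell$, which proves the first assertion. The second follows as in Corollary~\ref{cor:E}. \qed

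\subsection{Proof of Theorem~\ref{thm:H3}}
Let $z_0$ be a zero-cycle of degree one, and let $\beta\in H^3_{\nr}(X,\Q_\ell/\Z_\ell(2))$ be everywhere locally trivial. Its value at $z_0$ is a locally trivial class in $H^3(k,\Q_\ell/\Z_\ell(2))$, hence zero. So $\beta$ vanishes over every extension of $k$ over which it becomes constant. In particular, it vanishes over the splitting field $K$ of $\Pic(\ov X)$, over which $X$ is rational. As in \S\ref{sec:pfmain}, we may therefore assume $(\star)$.

For $E\supset k$ with $K_E$ a field, Merkurjev--Suslin \cite[\S15]{MS} give an exact sequence
\begin{equation}\label{eq:MS}
K_2(K_E)\xrightarrow{\Cor}K_2(E)\xrightarrow{\psi\,\cup}H^3(E,\Q_\ell/\Z_\ell(2))\to H^3(K_E,\Q_\ell/\Z_\ell(2)).
\end{equation}
So $\beta=\psi\cup\xi$ with $\xi\in K_2(k(X))$. As $\beta$ is unramified, each tame symbol of $\xi$ is a norm from $K$. Thus $\partial\xi_K=N(\eta)$ for some $\eta\in\bigoplus_CK(C)^\times$.

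The cycle $\divf(\eta)$ has norm zero in the permutation module $Z_0(X_K)$. So it equals $(\sigma-1)z$ for some cycle $z$. Subtracting a multiple of $z_0$, we may assume that $\deg z=0$, and then $z=\divf(\eta')$ for some $\eta'$. Replacing $\eta$ by $\eta-(\sigma-1)\eta'$, we may assume that $\eta\in\sZ$. It then defines a class $c\in H^1(k,S)$ with $\delta(c)=\xi$ in $\wh H^0(G,M_k)$.

Since $\beta$ is locally trivial, \eqref{eq:MS} shows that $\delta(c_v)=0$ at every non-split place $v$. By \eqref{eq:bloch} and Theorem~\ref{thm:key}, we get $\delta(c)=0$. By \eqref{eq:norm}, the class $\beta=\psi\cup\xi$ is constant. Hence $\beta=0$. \qed

\end{document}
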